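\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Lie}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Riem}{\operatorname{Riem}}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[Maximally superintegrable metrics]{Analyticity and algebraicity of
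maximally superintegrable metrics in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a smooth Riemannian metric in dimension $n$ is locally Nash,
and hence real-analytic, if its geodesic flow has $2n-1$ functionally
independent integrals that are polynomial in the momenta. The dimension and
the degrees are arbitrary, and nothing is assumed about the set where the
integrals become dependent. This establishes in all dimensions a property
conjectured by Matveev for surfaces. From dimension three on, the assertion
is false in Lorentzian signature. We first prove a rigidity theorem for
formal metrics. A multiplicity estimate confines its possible failure to
complex null hyperplanes, which are then excluded by means of their complex
conjugates. Rigidity gives a uniform degree bound for the algebraic relations
between Taylor series, and a continuation argument turns these into relations
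between functions. Analyticity also follows for natural Hamiltonians.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a connected smooth Riemannian manifold of dimension $n\ge2$,
and let $H=g^{ij}p_ip_j$. A \emph{Killing tensor} is a function on $T^*M$
that is a homogeneous polynomial in the momenta and Poisson commutes with
$H$. At most $2n-1$ such functions can be functionally independent. We call
$g$ \emph{maximally superintegrable} if there are Killing tensors
$F_1,\dots,F_{2n-1}$ with
\begin{equation*}\tag{S}\label{eq:S}
 dF_1\wedge\dots\wedge dF_{2n-1}\ne0\quad\text{at some point of }T^*M.
\end{equation*}
Killing tensors solve a linear system of finite type, so they are analytic
whenever the metric is. We are concerned with the opposite direction, namely
with the regularity that \eqref{eq:S} imposes on the metric.

For surfaces, Matveev conjectured that \eqref{eq:S} forces $g$ to be
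real-analytic \cite{Mat}. He proved that the Poisson bracket of two integrals
is an algebraic function of the integrals and the Hamiltonian. He also proved
a special case of the conjecture and used it to solve two problems of
Bolsinov, Kozlov and Fomenko. In higher dimensions the structure theory has
concentrated on quadratic integrals, see \cite{MPW,KSV}. We know of no
regularity theorem for $n\ge3$ and integrals of unrestricted degree.

The case $n\ge3$ has a difficulty of its own. Lorentzian plane waves satisfy
\eqref{eq:S} and depend on an arbitrary smooth function
(Section~\ref{sec:scope}). The free function is carried by a foliation by
totally geodesic null hypersurfaces. Such foliations also occur in the
complexification of a Riemannian metric, for instance of every rotationally
symmetric one. A proof must therefore use the signature, although the
obstruction itself is complex.

Recall that a function is \emph{locally Nash} if it is real-analytic and
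locally satisfies a nontrivial polynomial equation over the coordinates.
Our main result is the following.

\begin{maintheorem}\label{thm:main}
Let $g$ be a maximally superintegrable $C^\infty$ Riemannian metric on a
connected manifold of dimension $n\ge2$.
\begin{enumerate}
\item Every point has smooth local coordinates in which the components of $g$
and of all Killing tensors are locally Nash. In particular, $g$ is
real-analytic for an analytic structure compatible with the smooth one.
\item Suppose that $\deg F_a\le d$ for all $a$. Regard the components of $g$,
$\nabla^i\Riem$ and $\nabla^iF_a$, $i\le j$, as functions on a connected
component of the linear frame bundle. Any $n^2+n+1$ of them satisfy a
nontrivial polynomial relation of degree at most $D(n,d,j)$.
\end{enumerate}
\end{maintheorem}

The substance of the theorem is the case $n\ge3$. Surfaces are covered by a
small part of the argument. Analyticity has two direct consequences.

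\begin{corollary}\label{cor:uc}
If a maximally superintegrable Riemannian metric has constant curvature, is
Einstein, or is locally symmetric on a nonempty open set, then it has the
same property on all of $M$.
\end{corollary}

\begin{corollary}\label{cor:natural}
Let $g$ be a smooth Riemannian metric and $U$ a smooth function. If
$|p|_g^2+U$ has $2n-1$ integrals that are polynomial in the momenta and
independent on a dense set, then $g$ and $U$ are real-analytic for a common
compatible analytic structure.
\end{corollary}

The strategy comes from Wiesendorf's proof that smooth Dupin hypersurfaces are
locally Nash \cite{W}. He bounds the degree of the algebraic relations on
the regular pieces, and then continues them across the singular locus by
finite jets and resultants. We use his continuation argument, in a version for
Taylor series (Lemma~\ref{lem:cont}). His degree bound rests on the rational
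parametrization of curvature surfaces, which has no counterpart here. We
replace it by a rigidity theorem. Roughly, a deformation of the metric and its
integrals that preserves their algebraic relations is a change of coordinates.

Viewing points as a family of complex subvarieties in the space of geodesics is
familiar from twistor theory, see \cite{LM}. The multiplicity estimate combines
two known devices. These are the auxiliary polynomial of algebraization
theorems, as in \cite{Bost}, and the propagation of multiplicities along
chains of curves, as in \cite{Nadel}.

Section~\ref{sec:def} reduces rigidity to the absence of poles of a rational
vector field. Section~\ref{sec:mult} shows that poles can only lie on null
hyperplanes, and Section~\ref{sec:null} excludes these. Sections~\ref{sec:degree}
and~\ref{sec:cont} contain the degree bound and the continuation argument. The
last section discusses examples and scope.

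\section{Deformations with fixed relations}\label{sec:def}

We write $\{F,G\}=\sum(F_{p_i}G_{x^i}-F_{x^i}G_{p_i})$ and $X_F=\{F,\cdot\}$.
The Poisson bivector is $\pi$, and $p^\sharp=\partial H/\partial p$ is the
velocity. All fields have characteristic zero.

\subsection{Killing tensors and valuations}
A Killing tensor on a connected manifold is determined by a finite jet at any
point \cite{Wolf}. For a formal metric in $n$ variables over a field, the term
of lowest order in $x$ of a Killing tensor is a Killing tensor of a constant
metric. Those of degree $d$ form a space of dimension $O(d^{2n-2})$
\cite{Thompson}. Counting monomials gives the following fact; compare
\cite[Theorem~3]{Mat}.
\begin{itemize}
\item[(K)] The Killing tensors of a formal metric in $n\ge1$ variables generate
an algebra of transcendence degree at most $2n-1$.
\end{itemize}

The maximal minors of the Jacobian matrix of $F_1,\dots,F_{2n-1}$ are
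proportional to the components of $X_H$, that is,
\begin{equation}\label{eq:J}
 dF_1\wedge\dots\wedge dF_{2n-1}=J\,\iota_{X_H}(dx\,dp).
\end{equation}
The components of $p^\sharp$ are independent linear forms and $n\ge2$, so $J$
is a homogeneous polynomial. Since $X_H$ preserves both forms, $J$ is a Killing
tensor. Under \eqref{eq:S}, its Taylor series is thus nonzero at every point
of $M$.

We also use a standard property of valuations. Let $k\subset L$ be fields, let
$\sigma\in L[p]$ be irreducible, and let $\nu$ be the order along $\sigma=0$.
\begin{itemize}
\item[(V)] If a subfield $\mathcal E\subset L(p)$ has transcendence degree
$r<\infty$ over $k$ and $\nu$ is nontrivial on $\mathcal E$, then the residue
field of $\mathcal E$ has transcendence degree $r-1$ over $k$.
\end{itemize}
Indeed, we may assume that $\mathcal E$ and $L$ are finitely generated. The
assertion is clear for $L(p)$. Passing to $\mathcal E$ lowers the residual
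transcendence degree by at most $\trdeg(L(p)/\mathcal E)$, which gives the
lower bound. For the upper bound, an element of positive order is transcendental
over lifts of algebraically independent residues.

\subsection{The rigidity theorem}
A \emph{superintegrable datum} consists of the following objects:
\begin{itemize}
\item a formally real field $K_0$ with commuting derivations
$\partial_1,\dots,\partial_n$ and field of constants $k_0$;
\item a form $H\in K_0[p]$ that is a sum of squares of $n$ independent linear
forms;
\item Killing tensors $F_1,\dots,F_r\in K_0[p]$, $r\ge2n-1$, such that the
polynomial $J$ of \eqref{eq:J} is nonzero.
\end{itemize}
The Taylor series at any point of a maximally superintegrable manifold give such
a datum, with $K_0=\Frac\R[[x]]$ and $k_0=\R$.

Let $K$ be obtained by adjoining $\sqrt{-1}$ to a real closure of $K_0$. It is
algebraically closed and has a conjugation. Derivations of $K_0$ extend uniquely
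to $K$ and commute with conjugation. Let $k$ be the field of constants of $K$,
which is algebraic over $k_0$. Take a second copy $\Omega$ of $K$, put
$\Oc=\Omega[[x^1,\dots,x^n]]$ with maximal ideal $\fm$, and identify $K$ with
its image under
\[
 K\longrightarrow\Oc,\qquad f\longmapsto\sum_\alpha(\partial^\alpha f)\,x^\alpha/\alpha!.
\]
The origin then behaves like a general point in two respects.
\begin{itemize}
\item[(G1)] An element of $K$ that vanishes at $x=0$ is zero, and irreducible
forms in $K[p]$ are prime in $\Oc[p]$.
\item[(G2)] Vectors with entries in $K$ that are linearly independent over $k$
are linearly independent over $\Omega$.
\end{itemize}
The first property holds because evaluation at $x=0$ is the identity
$K\to\Omega$. The second is the Wronskian criterion
\cite[Chapter~II, \S1]{Kolchin}.

Let $\xi$ be a derivation of $K_0$ that vanishes on $k_0$. From now on it acts
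on $\Oc[p]$ through the coefficients in $\Omega$, fixing $x$ and $p$. It vanishes
on $k$ and is a derivation of the Poisson bracket.

\begin{theorem}[Rigidity]\label{thm:rigid}
There is a formal vector field $L\in\Oc^n$ such that
$\xi F=\{L\cdot p,F\}$ for $F=H,F_1,\dots,F_r$.
\end{theorem}

Let $\Fc_k$ and $\Fc_\Omega$ be the fields generated by the Killing tensors in
$K[p]$ and in $\Oc[p]$. Both are closed under the bracket. By (K) and (G2),
they have transcendence degree $2n-1$ over $k$ and over $\Omega$, respectively.

Since $J\ne0$, there is a vector field $\zeta$ with coefficients in
$\Frac\Oc[p]$ such that $\zeta F_a=\xi F_a$ for $a\le2n-1$. It is unique
modulo $X_H$, and we may normalize it by $\zeta x^i=0$ for any one $i$.
It then commutes with the scaling of $p$. By Cramer's rule its denominator
divides $J\,\partial H/\partial p_i$. Hence $J\,\zeta\wedge X_H$ is polynomial.

The derivations $\zeta$ and $\xi$ agree on a transcendence basis of $\Fc_k$, and
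so on $\Fc_k$. Therefore $(\Lie_\zeta\pi)(dF,dG)=0$ for $F,G\in\Fc_k$. These
differentials span the annihilator of $X_H$, and we obtain
\begin{equation}\label{eq:poisson}
 X_H\wedge\Lie_\zeta\pi=0,\qquad
 X_H\wedge\bigl([\zeta,X_G]-X_{\zeta G}\bigr)=0\quad\text{if }X_HG=0.
\end{equation}

\begin{proposition}\label{prop:nopole}
The bivector $\zeta\wedge X_H$ has coefficients in $\Oc[p]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}, assuming Proposition~\ref{prop:nopole}]
Let $\zeta'$ be the $\partial_x$-part of $\zeta$. The bivector
$\zeta'\wedge p^\sharp$ is linear in $p$, and its product with $p^\sharp$
vanishes. By exactness of the Koszul complex it equals $L\wedge p^\sharp$ with
$L\in\Oc^n$. After changing $\zeta$ by a multiple of $X_H$, the field
$\Theta=\zeta-X_{L\cdot p}$ has no $\partial_x$-part. As $\Theta\wedge X_H$ is
polynomial, $\Theta=\sum A_{ij}p_j\partial_{p_i}$ with $A_{ij}\in\Oc$. The terms
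of $X_H\wedge\Lie_\Theta\pi=0$ with two factors $\partial_x$ give
$p^\sharp\wedge\sum_jA_{ij}\partial_{x^j}=0$ for all $i$. Thus $\Theta=0$.
\end{proof}

\subsection{Polar divisors}
Call $E=\{\sigma=0\}$ a \emph{polar divisor} if $\sigma\in K[p]$ is an
irreducible factor of $J$ along which $\zeta\wedge X_H$ has a pole. We must show
that there is none. Write $N\ge1$ for the order of the pole and
\[
 J=\sigma^eJ_0,\qquad \sigma\nmid J_0.
\]
Since $X_HJ=0$, we have $X_H\sigma\in(\sigma)$. Thus $X_H$ and $X_\sigma$ are
both tangent to $E$. The conjugate of a polar divisor is polar, because
$\zeta\wedge X_H$ is real. We normalize $\zeta$ with an index $i$ such that
$\sigma\nmid\partial H/\partial p_i$, so that $\zeta$ has a pole of order $N$.

\begin{lemma}\label{lem:polar}
Let $E$ be a polar divisor.
\begin{enumerate}
\item[(a)] There are $y_1,\dots,y_{2n-2}\in\Fc_k$ of order zero along $E$ whose
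restrictions $\bar y_i$ are algebraically independent over $\Omega$. The
residue field of $\Fc_\Omega$ is algebraic over $\Omega(\bar y)$.
\item[(b)] The differentials $d\bar y_i$ are linearly dependent on $E$.
\item[(c)] The field $X_\sigma$ annihilates the residue field of $\Fc_\Omega$.
\item[(d)] If $\sigma$ is linear and $n\ge3$, then
$\sigma^N\zeta=bX_\sigma+cX_H$ along $E$, where $b\ne0$ and
$X_\sigma(b^eJ_0^{N-1})=0$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (V), applied to both fields, and from (G2).

Put $s=J^{1/e}=\lambda\sigma$, where $\lambda^e=J_0$. This is a first integral
and a uniformizer in an unramified extension of the local ring of $E$. The
derivation $\xi$ preserves that ring. Hence $\zeta s=\xi s$ and
$\zeta y_i=\xi y_i$ are regular along $E$. If (b) failed, $ds$ and the $dy_i$
would be a basis of the annihilator of $X_H$ along $E$. Then $\zeta$ would be
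regular modulo $X_H$, which it is not.

Write $\zeta=s^{-N}Z$, where $Z$ is regular and $Z\wedge X_H\ne0$ along $E$.
For $G=y_i$ or $G=s$, equation \eqref{eq:poisson} shows that
\begin{equation}\label{eq:bracket}
 [\zeta,X_G]=s^{-N}[Z,X_G]+Ns^{-N-1}(X_Gs)Z
\end{equation}
is regular modulo $X_H$. Thus $X_{y_i}s=0$ on $E$, that is,
$X_\sigma\bar y_i=0$. Together with (a) this proves (c).

The most singular term of $X_H\wedge\Lie_\zeta\pi=0$ gives
$X_H\wedge X_s\wedge Z=0$ along $E$. Under the assumptions of (d), the projections
of $X_s$ and $X_H$ to the base are independent at a general point of $E$. Hence
$Z=b_1X_s+c_1X_H$ along $E$ with $b_1\ne0$. Taking $G=s$ in \eqref{eq:bracket}
gives $X_sb_1=0$ on $E$. Finally, $b=b_1\lambda^{1-N}$.
\end{proof}

\section{A multiplicity estimate on polar divisors}\label{sec:mult}

By Lemma~\ref{lem:polar}, the $\bar y_i$ are algebraically independent but
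functionally dependent. This produces polynomials in them that vanish to very high
order at a point. We show that such vanishing spreads along geodesics in $E$.

Fix a polar divisor $E$, and let $E_0$ be its fiber over $x=0$. After a linear
change of coordinates and a rescaling, $\sigma$ is monic in $p_n$. Then
$A=\Oc[p]/(\sigma)$ is a free $\Oc$-module with a monomial basis. A point of
$E_0$ is \emph{good} if it is a smooth point at which all $\bar y_i$ are regular.

Let $P$ be a polynomial over $\Omega$ of degree at most $d$, $d\ge1$, and put
$G=P(\bar y)$. We attach two kinds of increasing sequences of ideals of $\Oc$
to $P$.
\begin{itemize}
\item Let $0\ne B\in A$ satisfy $B\bar y_i\in A$ for all $i$. Then $\fa_j$ is
generated by the derivatives of order at most $j$ of the coefficients of $B^dG$.
\item Let $\iota$ be a formal section of $E$ over the base through a good point.
Then $\fb_j$ is generated by the restrictions to $\iota$ of all derivatives of
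$G$ on $E$ of order at most $j$.
\end{itemize}
Two such families are \emph{equivalent} if each is contained in the other after
a shift of $j$ by $Cd$, where $C$ is independent of $P$, $d$ and $j$.

\begin{lemma}\label{lem:compare}
All these families are equivalent.
\end{lemma}

\begin{proof}
Every good point admits a $B$ that does not vanish there, and any two choices
of $B$ that are nonzero on $E_0$ are both nonzero at some good point. We only use
such $B$. It suffices to treat the case where $B$ is nonzero at the point of
$\iota$. Then $G$ may be replaced by $T=B^dG$ in the definition of $\fb_j$, and
$\fb_j\subset\fa_j$ is clear.

The degree of $T$ is at most $C'd$. A polynomial of this degree that is nonzero
on $E_0$ vanishes to order at most $Cd=C'd\deg\sigma$ at a smooth point, by
B\'ezout's theorem in a general plane. Consider the $\Oc$-linear map that sends
an element of $A$ of degree at most $C'd$ to its fiber derivatives of order at
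most $Cd$ along $\iota$. It is injective modulo $\fm$, so it has a left inverse.
The coefficients of $T$ are therefore $\Oc$-linear combinations of these fiber
derivatives. Differentiating $j$ times gives $\fa_j\subset\fb_{j+Cd}$.
\end{proof}

Fix one family $\fa_j$. Call a formal vector field $W$ on the base
\emph{admissible} if there is a constant $C$ with
\[
 W^i\fa_j\subset\fa_{j+Cd}\qquad\text{for all }i,\ j,\ d\text{ and }P.
\]
The point is that the shift does not depend on $i$.

\begin{lemma}\label{lem:admissible}
Let $Y$ be a vector field on $E$ that annihilates the $\bar y_i$. Suppose that
its projection to the base is nonzero at a good point. Then there is a
$Y$-invariant section through this point, and the field $W$ induced on the base
is admissible.
\end{lemma}

\begin{proof}
Choose any section over a hypersurface transverse to the projection of $Y$, and
extend it by the formal flow of $Y$. Since $YG=0$, the field $Y$ preserves the
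ideal generated by the derivatives of $G$ of order at most $j$. Hence
$W\fb_j\subset\fb_j$, and Lemma~\ref{lem:compare} applies.
\end{proof}

The velocities of good points span at least a hyperplane. Taking $Y=X_H$, we
obtain admissible fields $W_1,\dots,W_{n-1}$ that are independent at the origin.
Their successive flows, starting at the origin, sweep out a smooth formal
hypersurface $S=\{z=0\}$.

\begin{proposition}\label{prop:tangent}
Every admissible field is tangent to $S$.
\end{proposition}

\begin{proof}
By (G1), the differentials $d\bar y_i$ attain their generic rank at some good
point. This rank is at most $2n-3$ by Lemma~\ref{lem:polar}(b). Near that point,
all $\bar y_i$ are therefore power series in at most $2n-3$ of them. Vanishing
of $G$ to order $m$ imposes $O(m^{2n-3})$ linear conditions on $P$, which has at
least $d^{2n-2}/(2n-2)!$ coefficients. We thus find polynomials $P_d\ne0$ whose
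vanishing orders $m_d$ satisfy $m_d/d\to\infty$. By Lemma~\ref{lem:compare},
their ideals satisfy $\fa_{Cd}\subset\fm$ for each fixed $C$ and all large $d$.

Fix $C$, take $d$ large, and let $f\in\fa_{Cd}$. Admissibility gives
\[
 (W_1^{i_1}\cdots W_{n-1}^{i_{n-1}}f)(0)=0\qquad\text{for all }i_1,\dots,i_{n-1}.
\]
Up to factorials, these are the Taylor coefficients of $f|_S$. Hence
$\fa_{Cd}\subset(z)$. If $W$ is admissible, it follows that
$W^i\fa_0\subset(z)$ for all $i$ once $d$ is large.

By Lemma~\ref{lem:polar}(a), the ideal $\fa_0$ contains a nonzero element
$z^af_0$ with $z\nmid f_0$. Since $W^a(z^af_0)\equiv a!\,(Wz)^af_0$ modulo $z$,
we conclude that $Wz\in(z)$.
\end{proof}

\begin{corollary}\label{cor:null}
Every polar divisor is a hyperplane $\sigma=\ell\cdot p$, where $\ell$ is null
and $\ell^\perp$ is integrable. Thus $\sigma$ is a unit times $\{H,u\}$ for some
$u\in\Oc$ with $du(0)\ne0$.
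\end{corollary}

\begin{proof}
By Lemma~\ref{lem:admissible} for $Y=X_H$, the velocities of all good points lie
in $T_0S$. Hence $\sigma=\ell\cdot p$ is linear, and $W_1,\dots,W_{n-1}$ is a frame
of $\ell^\perp$. It is tangent to $S$, so $S$ is an integral manifold of
$\ell^\perp$. The Frobenius obstruction then vanishes at the origin, and by (G1)
it vanishes identically.

By Lemma~\ref{lem:polar}(c), we may also take $Y=X_\sigma$, which projects to
$\ell$. Thus $\ell(0)\in T_0S=\ell(0)^\perp$, and $\ell$ is null by (G1).
\end{proof}

\section{Null hyperplanes}\label{sec:null}

Positivity of the metric has not been used so far. It implies that a null vector
$\ell\ne0$ satisfies $g(\ell,\bar\ell)\ne0$. Hence a polar hyperplane $E$ and its
conjugate $\bar E$ are distinct. We show that this pair splits off a surface.

\subsection{Invariance of the leading coefficient}

\begin{lemma}\label{lem:moving}
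Let $n\ge3$, and let $E$ be polar. Every prime factor $\delta$ of $J_0|_E$
satisfies $X_\sigma\delta\in(\delta)$.
\end{lemma}

\begin{proof}
Suppose that this fails for $\delta$. Let $\Delta\subset E$ be its zero set, and
put $\rho=\ord_\Delta(J_0|_E)/e>0$. A nonzero rational function on $E$ that is
annihilated by $X_\sigma$ has order zero along $\Delta$. Thus
Lemma~\ref{lem:polar}(d) gives
\[
 \ord_\Delta b=-(N-1)\rho.
\]
Normalize $\zeta$ by $\zeta x^i=0$, where $\partial H/\partial p_i$ does not
vanish identically on $\Delta$. Then $\ord_\Delta c\ge\ord_\Delta b$, and at a
general point of $\Delta$ the poles of $\zeta$ are those of $\zeta\wedge X_H$.

Multiply $\zeta J/J=\xi J/J$ by $\sigma^N$. This shows that
$f=\sigma^{N-1}\zeta\sigma$ is regular along $E$, with restriction
\[
 f|_E=-\frac{b\,X_\sigma J_0}{eJ_0}-\frac{c\,X_HJ_0}{eJ_0}
      +\sigma^{N-1}\xi\sigma.
\]
Here $X_HJ_0/J_0=-eX_H\sigma/\sigma$ is polynomial. So $f|_E$ has a pole of order
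exactly $(N-1)\rho+1$ along $\Delta$, with leading part
$-\rho bX_\sigma\delta/\delta$. Hence $\Delta$ lies in a second polar divisor
$E'$, whose data we mark with a prime. By Corollary~\ref{cor:null},
$\Delta=E\cap E'$. We may take $\delta=\sigma'$, and then
$\{\sigma,\sigma'\}\ne0$ on $\Delta$.

No third polar divisor contains $\Delta$. To see this, rescale for the moment so
that $\sigma=\{H,u\}$ and $\sigma'=\{H,u'\}$, and write
$\{H,\sigma\}=\beta\sigma$. If $g(\ell,\ell')=0$, then $\{\sigma,u'\}=0$.
Applying $X_H$ gives $\{\sigma,\sigma'\}=-\sigma\{\beta,u'\}$, which vanishes on
$\Delta$. Thus $g(\ell,\ell')\ne0$, and the plane spanned by $\ell,\ell'$ has no
further null direction.

It follows that $(\sigma')^{N'}f$ is regular at a general point of $\Delta$. The
situation is symmetric in $E$ and $E'$, because $\sigma$ divides $J_0'$. We obtain
\begin{equation}\label{eq:ineq}
 (N-1)\rho\le N'-1,\qquad (N'-1)\rho'\le N-1,\qquad
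 \rho\ge e'/e,\qquad\rho'\ge e/e'.
\end{equation}
If $N\ge2$, these inequalities give $\rho\rho'\le1$. If $N=1$, then $N'=1$, and
we compute $\sigma'\zeta\sigma$ on $\Delta$ in two ways. Restricting first to $E$
gives $-\rho b\{\sigma,\sigma'\}$. Restricting first to $E'$ gives
$-b'\{\sigma,\sigma'\}$. Thus $b'=\rho b$ on $\Delta$, and likewise $b=\rho'b'$.
Since $b\ne0$ on $\Delta$, we get $\rho\rho'=1$. In both cases $\rho=e'/e$ and
$\rho'=e/e'$.

Now let $0\ne F\in K[p]$ be a first integral, with orders $a$ and $a'$ along $E$
and $E'$. Lemma~\ref{lem:polar}(c), applied to $F^e/J^a$, shows that
$(F/\sigma^a)|_E$ has order $a\rho$ along $\Delta$. Hence $a\rho\ge a'$, and
similarly $a'\rho'\ge a$. Both are therefore equalities, and
$F/(\sigma^a(\sigma')^{a'})$ does not vanish identically on $\Delta$. Each $y_i$
is a quotient of two such integrals with the same $a$. Consequently all $y_i$
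are regular at a general point of $\Delta$ over $x=0$.

Choose a section $\iota$ through such a point that lies in $\Delta$. On $E$, the
field $X_\sigma$ is transverse to $\Delta$ and annihilates $P(y)$. So the ideals
$\fb_j$ of $P(y)|_E$ along $\iota$ coincide with those of $P(y)|_\Delta$. The same
holds for $P(y)|_{E'}$, by Lemma~\ref{lem:polar}(c) for $E'$.

The proofs of Lemmas~\ref{lem:compare} and~\ref{lem:admissible} apply equally to
the functions $y_i|_{E'}$. The families of ideals defined by $E$ and by $E'$ are
thus equivalent. Hence $X_H$ on $E'$ also induces admissible fields for $E$.
Their values at the origin span $\ell'(0)^\perp\ne T_0S$, contrary to
Proposition~\ref{prop:tangent}.
\end{proof}

\subsection{Reduction to a warped product}

\begin{lemma}\label{lem:warped}
If $n\ge3$ and $E$ is polar, there are formal coordinates
$(u,v,t^1,\dots,t^{n-2})$ in which $E=\{p_v=0\}$, $\bar E=\{p_u=0\}$ and
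\[
 H=H_0(t,p_t)+a(t)\,h,\qquad h=\mu(u,v)\,p_up_v,
\]
where $a$ and $\mu$ are units.
\end{lemma}

\begin{proof}
Let $u$ and $v$ be the functions of Corollary~\ref{cor:null} for $E$ and
$\bar E$. As $J$ is real, $\bar\sigma$ divides $J_0$. Lemma~\ref{lem:moving}
gives $\{\sigma,\bar\sigma\}\in(\sigma,\bar\sigma)$, so $\ell$ and $\bar\ell$ span
an integrable distribution. Let $t^1,\dots,t^{n-2}$ be independent first integrals
of it. Since $g(\ell,\bar\ell)$ is a unit, $(u,v,t)$ are coordinates. In these
coordinates $H=\Lambda p_up_v+H_0$, where $\Lambda$ is a unit and $H_0$ is
quadratic in $p_t$. We may take $\sigma=p_v$ and $\bar\sigma=p_u$. Invariance of
$E$ and $\bar E$ under $X_H$ says that $H_0$ is independent of $v$ and $u$.

On $E$ we have $X_\sigma=\partial_v$ and $X_H=\Lambda p_u\partial_v+X_0$, where
$X_0=X_{H_0}$. By Lemma~\ref{lem:moving}, $\partial_vJ_0=\gamma J_0$ on $E$ for
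some $\gamma\in\Oc$. The equation $X_HJ=0$ becomes
\[
 (\Lambda\gamma-e\Lambda_v)\,p_uJ_0+X_0J_0=0\qquad\text{on }E.
\]
The operator $X_0$ raises the degree in $p_t$ by one. The term of lowest degree
in $p_t$ thus gives $\gamma=e\,\partial_v\log\Lambda$, and then $X_0J_0=0$.
Differentiating this in $v$ yields $X_0\gamma=0$. Hence
$\partial_t\partial_v\log\Lambda=0$. The same argument on $\bar E$ gives
$\partial_t\partial_u\log\Lambda=0$, so $\Lambda=a(t)\mu(u,v)$.
\end{proof}

\subsection{The surface factor}
Let $h=\mu p_up_v$ be a formal surface metric over $\Omega$, and let $R_h$ be the
algebra generated by its Killing tensors. Put $\Dc=h^{-1}X_h$, and define
\[
 \Nc=\{G\in\Omega[[u,v]][p_u,p_v]\mid \Dc^jG\text{ is polynomial for all }j\}.
\]
The operator $\Dc$ is a derivation of the product and of the bracket, and it lowers
the degree by one. Thus $\Nc$ is a graded Poisson algebra on which $\Dc$ is locally
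nilpotent, with kernel $R_h$. In particular, $\trdeg\Nc\le\trdeg R_h+1\le4$.
Residues below are taken along $p_v=0$, where $X_h=\mu p_u\partial_v$.

\begin{lemma}\label{lem:surface}
After possibly interchanging $u$ and $v$, the following hold.
\begin{enumerate}
\item[(a)] If $\trdeg R_h=3$, there are homogeneous $y,Q\in\Frac R_h$ with residues
$\varphi(u)$ and $\psi(u)p_u^j$, where $\varphi'\ne0$, $\psi\ne0$ and $j\ne0$.
\item[(b)] The residues of $\Frac\Nc$ that are independent of $v$ form a field
$\mathcal K$ of transcendence degree at most two over $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F$ be a Killing tensor of degree $d$ and of order $i$ along $p_v=0$. The
residue of $F/h^i$ has the form $\psi(u)p_u^{d-2i}$. If $d=2i$ always held for
both null lines, every Killing tensor would be a constant times a power of $h$.
So $Q$ exists for one of the two lines. By (V), the residues above generate a field
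of transcendence degree two. Hence some quotient of their powers has degree zero
and is nonconstant. This gives $y$.

(b) By (V), we may assume that $\trdeg\Nc=4$, so that $\trdeg R_h=3$ and
$\Dc\ne0$ on $\Nc$. It suffices to find a residue that depends on $v$, since
$\mathcal K$ is algebraically closed in the residue field.

Choose a homogeneous $G\in\Nc$ with $\Dc G\ne0=\Dc^2G$. Then $\tau=G/\Dc G$ is
homogeneous of degree one and satisfies $\{h,\tau\}=h$. Every element of
$\Frac\Nc$ with these two properties has order at most one along $p_v=0$. Choose
$\tau$ of maximal order $i$, and write $\tau=h^i\tau_0$. Then
$\{h,\tau_0\}=h^{1-i}$. If $i=1$, the residue of $\tau_0$ depends on $v$, as
required.

If $i\le0$, that residue is $\chi(u)p_u^{1-2i}$. On residues independent of $v$,
the operator $\{y,\cdot\}$ acts as $-\varphi'\partial_{p_u}$. Therefore
\[
 I=\frac{j}{1-2i}\cdot\frac{Q\,\{y,\tau\}}{\{y,Q\}}
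\]
has degree one and the same leading term as $\tau$. The Jacobi identity gives
$\{h,I\}=0$. Thus $\tau-I$ contradicts the maximality of $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nopole}]
Suppose that $E$ is polar. Then so is $\bar E$, and we are free to interchange
them. If $n=2$, Corollary~\ref{cor:null} shows that they are the two null lines of
$H=h$. The residues in Lemma~\ref{lem:surface}(a) are functionally independent,
which contradicts Lemma~\ref{lem:polar}(a),(b).

Let $n\ge3$, and use the coordinates of Lemma~\ref{lem:warped}. Then $h$ is a
Killing tensor of $H$ of order one along $E$. Let $F\in\Oc[p]$ be a first integral
of order $i$ along $E$, and put $\hat F=(F/h^i)|_E$. These functions generate the
residue field of $\Fc_\Omega$. By Lemma~\ref{lem:polar}(c), $\partial_v\hat F=0$.
It follows that $\{h,F\}$ vanishes on $E$, and in the same way on $\bar E$. Hence
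$\Dc F$ is again a polynomial first integral.

Expand $F=\sum t^\alpha p_t^\beta F_{\alpha\beta}$. Since $\Dc$ acts on the
coefficients, each $F_{\alpha\beta}$ lies in $\Nc$. Thus $\hat F$ is a series in
$t$, and a polynomial in $p_t$, with coefficients in $\mathcal K$. The equations
$X_H\hat F=0$ and $\partial_v\hat F=0$ give $X_0\hat F=0$. This is a linear system
over $\Omega$, and its solutions of bounded degree form a finite-dimensional
space. Hence $\hat F$ is a finite sum of products of Killing tensors of $H_0$ with
elements of $\mathcal K$.

By (K) and Lemma~\ref{lem:surface}(b), the residue field of $\Fc_\Omega$ has
transcendence degree at most
\[
 \bigl(2(n-2)-1\bigr)+2=2n-3.
\]
This contradicts Lemma~\ref{lem:polar}(a). There is no polar divisor, and the
proof of Theorem~\ref{thm:rigid} is complete.
\end{proof}

\section{A uniform degree bound}\label{sec:degree}

Put $q=n^2+n$, the dimension of the linear frame bundle. By a \emph{component}
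we mean a component of one of the tensors $g$, $\nabla^i\Riem$ and $\nabla^iF_a$
in a variable frame $\omega=(\omega^i_j)$. For a superintegrable datum this is an
element of $K_0(\omega)$, given by a universal formula.

\begin{proposition}\label{prop:degree}
Fix $n$, the degrees of $F_1,\dots,F_r$, and components $f_0,\dots,f_q$. There is
an integer $D$ such that, for every superintegrable datum with these degrees,
$f_0,\dots,f_q$ satisfy a nontrivial polynomial relation over $k_0$ of degree at
most $D$.
\end{proposition}

\begin{proof}
Consider a single datum. Choose a subfield $K_1\subset K_0$, finitely generated
over $k_0$, such that all $f_i$ lie in $K_1(\omega)$. The $k_0$-derivations of
$K_1(\omega)$ are spanned by the $\partial/\partial\omega^i_j$ and by derivations
$\xi$ of $K_1$. Extend such a $\xi$ to $K_0$.

By Theorem~\ref{thm:rigid}, $\xi$ acts on the Taylor series of $g$ and the $F_a$
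as the Lie derivative along a formal field $L$. By naturality, it acts in the same
way on curvature and on all covariant derivatives. At $x=0$, the Lie derivative
of a tensor involves only $L(0)$ and $DL(0)$. So $\xi$ acts on components as a
linear combination of the $q$ derivations $\partial_i$ and
$\partial/\partial\omega^i_j$. The differentials of $f_0,\dots,f_q$ over $k_0$ are
therefore linearly dependent. Hence these elements are algebraically dependent.

Superintegrable data with given degrees are the models of a first-order theory
in the language of differential fields, with symbols for the coefficients. For
each $D$, the existence of a relation of degree at most $D$ with constant
coefficients is a first-order sentence. Every model satisfies one of these
increasingly weak sentences. By the compactness theorem, one of them holds in
all models.
\end{proof}

\section{Continuation across the singular locus}\label{sec:cont}

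Proposition~\ref{prop:degree} gives a relation between Taylor series at each point,
and this relation might vary with the point. The next lemma rules that out. It is
a variant of \cite[Lemmas~3.2 and~3.4]{W}, and its proof follows the argument
given there.

\begin{lemma}[Continuation of formal relations]\label{lem:cont}
Let $V\subset\R^q$ be open and connected, and let $f\in C^\infty(V)$. Suppose that
for each $x\in V$ there is a nonzero polynomial $Q$ of degree at most $D$ such that
$Q(\cdot,f)$ is flat at $x$. Then $f$ is locally Nash.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of polynomials in $(X_1,\dots,X_q,Y)$ of degree at
most $D$. Let $I_x\subset\mathcal P$ consist of those $Q$ for which $Q(\cdot,f)$
is flat at $x$. Formal power series form a domain, so $I_x$ contains an irreducible
polynomial $P_x$. It necessarily involves $Y$.

If $Q\in\mathcal P$ is not divisible by $P_x$, their resultant in $Y$ is a nonzero
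polynomial in $X$ of degree at most $2D^2$. It lies in the ideal $(P_x,Q)$, so
$Q(\cdot,f)$ vanishes to order at most $2D^2$ at $x$. Therefore
$I_x=(P_x)\cap\mathcal P$, and this is the kernel of the linear map
\[
 Q\longmapsto\text{the }2D^2\text{-jet of }Q(\cdot,f)\text{ at }x.
\]
The rank of this map is a strictly increasing function of $\deg P_x$. Hence the
set $V_*$ on which $\deg P_x$ is maximal is open, and the $I_x$ form a smooth
bundle over it.

Let $x\mapsto Q_x$ be a local section of this bundle. Then
$\partial^\beta[Q_x(\cdot,f)](x)=0$ for all $\beta$. Differentiating this identity
in $x$ shows that $\partial Q_x/\partial x_i\in I_x$. So $I_x$ is locally constant
on $V_*$. On a component $V'$ of $V_*$ we may thus take $P_x=P$ fixed, and
$P(\cdot,f)=0$ there. At a boundary point $x\in V$ of $V'$, the function
$P(\cdot,f)$ is flat. Irreducibility makes $P_x$ a multiple of $P$ by a constant,
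so $x\in V_*$ and hence $x\in V'$. It follows that $V'=V$.

Over a small ball, remove the zeros of the leading coefficient and the discriminant
of $P$. On each of the finitely many remaining components, $f$ is one of the ordered
roots of $P$. Its graph over the ball is the relative closure of these pieces, and
is therefore semialgebraic. A smooth semialgebraic function is analytic
\cite[Chapter~8]{BCR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that the components contain local coordinates near any frame
$\omega_0$. Otherwise there is a curve $\omega_\varepsilon$ with nonzero initial
velocity along which all components are stationary at $\varepsilon=0$. Let
$\phi_\varepsilon$ be the normal parametrization determined by
$\omega_\varepsilon$. The Taylor coefficients of $\phi_\varepsilon^*F_a$ at the
origin are universal functions of the components, so they are stationary as well.

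Let $L$ be the derivative of $\phi_0^{-1}\circ\phi_\varepsilon$ at $\varepsilon=0$.
Then $\{L\cdot p,\phi_0^*F_a\}$ is flat at the origin for all $a$. The Taylor series
of $J$ is nonzero, so $X_{L\cdot p}$ is formally proportional to $X_H$. This gives
$L\wedge p^\sharp=0$, and hence $L$ is flat. But the one-jet of $L$ is the initial
velocity of $\omega_\varepsilon$, a contradiction.

Let $f_1,\dots,f_q$ be components that form coordinates near $\omega_0$, and let
$f_0$ be any other component. We may append any further Killing tensor to the list
$F_1,\dots,F_r$. Apply Proposition~\ref{prop:degree} to the Taylor series at each
point of $M$. It provides the hypothesis of Lemma~\ref{lem:cont}, so $f_0$ is
locally Nash in these coordinates.

The Levi-Civita connection defines a framing of the frame bundle by standard
horizontal and vertical fields. These fields map components to linear combinations
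of components. The framing is therefore locally Nash, and so is the dual coframe,
which includes the solder form $\theta$. Take a small $n$-dimensional affine slice
through $\omega_0$ that is transverse to the fibers. It is a local section, and its
affine coordinates are coordinates on $M$. In them, $g=\sum g_{ij}\theta^i\theta^j$
and all Killing tensors are locally Nash.

Isometries between analytic metrics are analytic, as they commute with the
exponential maps. Thus these charts form an analytic atlas, which proves (1).
For (2), take the relation given by Proposition~\ref{prop:degree} at one frame.
It extends to the connected component by analyticity. Only finitely many degrees
and choices of components occur for given $n$, $d$ and $j$.
\end{proof}

Corollary~\ref{cor:uc} follows because each of its conditions is the vanishing of
an analytic tensor.

\begin{proof}[Proof of Corollary~\ref{cor:natural}]
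Work on a small ball, and let $\epsilon>\sup U$. The Jacobi metric
$g_\epsilon=(\epsilon-U)g$ has Hamiltonian $H_\epsilon=|p|_g^2/(\epsilon-U)$. Its
level set $H_\epsilon=1$ is the energy level $\epsilon$ of the given system.

The even and odd parts in $p$ of an integral are integrals. Let $F=\sum F^{(j)}$
be such a part, of degree $d$, written as a sum of homogeneous terms. Then
$\sum F^{(j)}H_\epsilon^{(d-j)/2}$ agrees with $F$ on this level. By homogeneity
it is a Killing tensor of $g_\epsilon$. In a suitable fiber, the integrals are
independent outside a proper algebraic set, which contains only finitely many
energy spheres. Hence $g_\epsilon$ is maximally superintegrable for all but
finitely many $\epsilon$.

Choose two such values $\epsilon_1\ne\epsilon_2$. By Theorem~\ref{thm:main}, each
$g_{\epsilon_i}$ is analytic in some atlas. A smooth conformal diffeomorphism
between analytic Riemannian manifolds is analytic. For $n=2$ it is holomorphic or
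antiholomorphic, and for $n\ge3$ it preserves the analytic parallelisms of the
conformal Cartan bundles. So the two atlases are compatible, and they depend only
on the conformal class. In this analytic structure,
$g=(g_{\epsilon_1}-g_{\epsilon_2})/(\epsilon_1-\epsilon_2)$ and $U$ are analytic.
\end{proof}

\section{Examples and scope}\label{sec:scope}

The following well-known family, compare \cite{KT}, shows that the case $n\ge3$
depends on the signature.

\begin{proposition}[Plane waves]
For each $n\ge3$ there is a smooth Lorentzian metric on $\R^n$ that satisfies
\eqref{eq:S} and is not analytic in any compatible atlas.
\end{proposition}

\begin{proof}
Use coordinates $(u,v,x)\in\R\times\R\times\R^{n-2}$, choose a smooth function
$\kappa(u)$, and put
\[
 H=p_up_v+\tfrac12|p_x|^2+\tfrac12\kappa(u)|x|^2p_v^2.
\]
Let $\alpha_1,\alpha_2$ be independent solutions of $\alpha''+\kappa\alpha=0$.
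Direct differentiation shows that
\[
 H,\qquad p_v,\qquad \alpha_j(u)p_{x^i}-\alpha_j'(u)x^ip_v,\qquad
 p_v(2vp_v+x\cdot p_x)-2uH
\]
are first integrals. There are $2n-1$ of them. For fixed $u$ and $p_v\ne0$, they
determine $x$, $p_x$, $p_u$ and $v$ smoothly, so they are independent. The curvature
vanishes exactly where $\kappa=0$. It remains to take $\kappa\ne0$ with compact
support.
\end{proof}

The number of integrals in Theorem~\ref{thm:main} is sharp. For every smooth
positive function $f$, the metric $dt^2+f(t)^2g_{S^{n-1}}$ has $2n-2$ independent
Killing tensors, given by $H$ and the angular momenta. Polynomial dependence on the
momenta is also necessary. There are smooth nonanalytic Zoll metrics on spheres
\cite[Chapter~4]{Besse}, and their geodesic flows have $2n-1$ independent smooth
integrals.

The bound $D(n,d,j)$ comes from a compactness argument, and we give no explicit
value for it. Corollary~\ref{cor:natural} asserts analyticity only. We do not claim
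that a potential on Euclidean space is algebraic in Cartesian coordinates, and we do
not treat magnetic terms or integrals that are rational in the momenta.

\begin{thebibliography}{99}

\bibitem{Besse} A.~L. Besse, \emph{Manifolds all of whose geodesics are closed},
Springer, 1978.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real algebraic geometry},
Springer, 1998.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over
number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{KT} A.~J. Keane and B.~O.~J. Tupper, \emph{Killing tensors in pp-wave
spacetimes}, Classical Quantum Gravity \textbf{27} (2010), 245011.

\bibitem{Kolchin} E.~R. Kolchin, \emph{Differential algebra and algebraic groups},
Academic Press, 1973.

\bibitem{KSV} J.~Kress, K.~Sch\"obel and A.~Vollmer, \emph{An algebraic geometric
foundation for a classification of second-order superintegrable systems in
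arbitrary dimension}, J. Geom. Anal. \textbf{33} (2023).

\bibitem{LM} C.~LeBrun and L.~J. Mason, \emph{Zoll manifolds and complex surfaces},
J. Differential Geom. \textbf{61} (2002), 453--535.

\bibitem{Mat} V.~S. Matveev, \emph{Real-analyticity of 2-dimensional
superintegrable metrics and solution of two Bolsinov--Kozlov--Fomenko conjectures},
arXiv:2501.18485.

\bibitem{MPW} W.~Miller, Jr., S.~Post and P.~Winternitz, \emph{Classical and quantum
superintegrability with applications}, J. Phys. A \textbf{46} (2013), 423001.

\bibitem{Nadel} A.~M. Nadel, \emph{The boundedness of degree of Fano varieties with
Picard number one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

\bibitem{Thompson} G.~Thompson, \emph{Killing tensors in spaces of constant
curvature}, J. Math. Phys. \textbf{27} (1986), 2693--2699.

\bibitem{W} S.~Wiesendorf, \emph{Analyticity and tautness of smooth Dupin
submanifolds}, arXiv:2610.04679.

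\bibitem{Wolf} T.~Wolf, \emph{Structural equations for Killing tensors of arbitrary
rank}, Comput. Phys. Commun. \textbf{115} (1998), 316--329.

\end{thebibliography}
\end{document}
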